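\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial^{\delta}}
\newcommand{\cut}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}

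\title{Universality for the Double-Dimer Loop Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the double-dimer loops on a general Temperleyan graph converge to nested $\CLE_4$, in the sense that their homotopy type in the complement of any finite set converges in law. The underlying planar graph only needs to have bounded density and to carry a random walk, possibly non-reversible, which converges to Brownian motion and satisfies a crossing estimate. We write Kenyon's topological correlators as determinants built from hitting matrices of the walk. Wilson's algorithm turns each of them into the mean of a random determinant whose size is the number of macroscopic branches of a spanning forest, and Schramm's finiteness theorem controls this size. The limit is identified on the square lattice, where it is known by work of Dub\'edat, Basok--Chelkak and Bai--Wan.
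\end{abstract}
\maketitle

\section{Introduction}
The superposition of two independent dimer covers of a planar graph consists of doubled edges and disjoint simple loops. This is the double-dimer model. Kenyon's conjecture (see \cite{Ken}) predicts that its loops converge to the nested conformal loop ensemble $\CLE_4$ \cite{SW}. A natural way to compare loop ensembles is to remove finitely many points, called punctures, from the domain. The \emph{lamination} of the ensemble is then the multiset of free homotopy classes of those loops that surround at least two punctures.

The conjecture has been studied on Temperleyan domains of the square lattice. Kenyon \cite{Ken} introduced topological correlators, which are generating functions for homotopy classes of loops, and proved their conformal invariance. Dub\'edat \cite{Dub} computed their limits in punctured domains. Basok and Chelkak \cite{BC} deduced that the law of the lamination converges, and an estimate of Bai and Wan \cite{BW} identified the limit with the lamination of $\CLE_4$. The recent preprint \cite{OAI} obtains convergence of the loops as curves for the square lattice in the half-plane.

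The limit is expected not to depend on the lattice. For the dimer height function, Berestycki, Laslier and Ray \cite{BLR} proved such a statement under three assumptions on the random walk of the underlying graph: an invariance principle, bounded density and a crossing estimate. Pang \cite{Pang} showed that the same assumptions imply convergence of the random walk loop soup. Double-dimer loops are level lines of a difference of two height functions, but level lines do not pass to a distributional limit. Moreover, the arguments of \cite{Ken,Dub} start from pointwise asymptotics of the inverse Kasteleyn matrix, which these assumptions do not provide. To our knowledge, no limit theorem for the loops was known in this generality. We prove the following.

\begin{theorem}\label{main}
Let $D$ be a Jordan domain and let $(\Gamma^\delta)_{\delta>0}$ satisfy the assumptions of Section~\ref{graph}. Let $\mathcal L^\delta$ be the double-dimer loop ensemble on a Temperleyan approximation of $D$ built from $\Gamma^\delta$, and let $\mathcal L$ be a nested $\CLE_4$ in $D$. For any distinct punctures $\lambda_1,\dots,\lambda_n\in D$, the law of the lamination of $\mathcal L^\delta$ converges in total variation, as $\delta\to0$, to that of the lamination of $\mathcal L$.
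\end{theorem}

No periodicity, reversibility or ellipticity is required. The theorem covers, for instance, almost every realization of $\Z^2$ with i.i.d.\ conductances bounded away from $0$ and $\infty$; see \cite{BLR} for other examples.

The proof has two parts. First we express a correlator as $\det(I-RH)$, where $H$ is a hitting matrix of the walk and $R$ solves a boundary value problem with jumps along cuts issued from the punctures. Formulas of this kind are familiar in the continuum \cite{Pal,GL}. The difficulty is to bound $R$, because the walk can wind around a puncture with an uncontrolled drift at small scales. We show that this drift is compensated by the flatness of harmonic functions there.

The second part uses the main idea of \cite{Pang}. Expanding $\log\det(I-RH)$ gives a weighted sum over macroscopic random walk loops. In \cite{Pang}, such loops are captured by finitely many branches of Wilson's algorithm, thanks to Schramm's finiteness theorem \cite{Sch}, and the limit is then read off from the square lattice. Our weights are signed and unbounded, so we apply this idea to the determinant itself instead of quoting the convergence of the loop soup. By Fomin's identity \cite{Fom}, $H$ may be replaced inside the determinant by a random matrix whose rank is the number of macroscopic branches of a spanning forest. This rank has uniformly bounded exponential moments of all orders, which takes the place of any regularity of the Green function.

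The invariance principle enters only once, to show that limits of discrete harmonic functions are harmonic.

Theorem~\ref{main} implies that the regions enclosed by the loops converge. Below, areas are measured in $D$.

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{main}, fix $\eps>0$. For small $\delta$, the ensembles $\mathcal L^\delta$ and $\mathcal L$ can be coupled so that, with probability at least $1-\eps$, there is a partial matching between their loops with the following properties. The interiors of two matched loops differ by a set of area at most $\eps$, and every unmatched loop encloses area at most $\eps$.
\end{corollary}

We do not prove convergence of the loops as curves, since neither statement excludes long thin filaments.

Section~\ref{background} describes the setting and recalls the results we use. Section~\ref{jump} introduces the discrete and continuum jump problems and derives the determinant formula. Section~\ref{limit} contains the proofs of Theorem~\ref{main} and Corollary~\ref{cor}.

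\section{Background and setup}\label{background}

\subsection{Graph discretization and assumptions}\label{graph}
Each $\Gamma^\delta$ is an infinite, connected, simple graph, properly embedded in $\C$ with straight edges. Oriented edges carry transition probabilities $q(x,y)\ge0$, and $(X_t)$ is the corresponding Markov chain. A function $h$ is \emph{harmonic} at $x$ if $h(x)=\sum_yq(x,y)h(y)$. Following \cite{BLR,Pang}, we assume:
\begin{enumerate}[(i)]
\item \textbf{(Invariance principle)} Started from a vertex nearest to $0$ and stopped on leaving any fixed disc around $0$, the walk converges in law to Brownian motion, uniformly up to reparametrization.
\item \textbf{(Bounded density)} The number of vertices in a disc of radius $\delta$ is bounded uniformly in the disc and in $\delta$.
\item \textbf{(Uniform crossing estimate)} Consider the rectangle $[0,3]\times[0,1]$ and the two discs of radius $1/4$ centered at $(1/2,1/2)$ and $(5/2,1/2)$. There are $\ell_0,\alpha>0$ such that the following holds for the image of this figure under any map $z\mapsto i^k\ell z+z_0$ with $k\in\Z$ and $\ell\ge\ell_0\delta$. From any vertex of the first disc, the walk reaches the second disc before leaving the rectangle with probability at least $\alpha$.
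\end{enumerate}
By placing $m$ rectangles end to end, we can force the walk to follow a prescribed route with probability at least $\alpha^m$. We call this \emph{chaining}. Throughout, $\delta$ is small. The constants $c,C,\beta>0$ may depend on the domain, the punctures and the family of graphs, but not on $\delta$.

\begin{lemma}\label{rsw}
There is a constant $L$ such that the following holds for all $z\in\C$ and $r\ge L\delta$.
\begin{enumerate}[(a)]
\item Every face of $\Gamma^\delta$ has diameter at most $L\delta/100$.
\item A walk started in $B(z,r)$ draws a circuit around $B(z,r)$ before leaving $B(z,2r)$ with probability at least $c$. Hence, for $r'>r$, it leaves $B(z,r')$ without hitting a given path from $B(z,r)$ to the complement of $B(z,r')$ with probability at most $C(r/r')^\beta$.
\item If $h\ge0$ is harmonic in $B(z,2r)$, then $\max h\le C\min h$ on $B(z,r)$. If $h\ge0$ is harmonic in $\{r/2<|x-z|<4r\}$, the same inequality holds on $\{r\le|x-z|\le2r\}$.
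\end{enumerate}
\end{lemma}
\begin{proof}
Chaining gives the circuits. This proves (b), and also (a) after enlarging $L$. For (c), let $x,y$ lie in the smaller set. By the maximum principle there is a path from $x$ to the complement of the larger set on which $h\ge h(x)$. This path crosses an annulus of fixed aspect ratio contained in the larger set. With probability at least $c$, the walk from $y$ draws a circuit in this annulus before leaving the larger set, and so hits the path. Thus $h(y)\ge ch(x)$.
\end{proof}

Let $\bd$ be a simple cycle of $\Gamma^\delta$ which converges to $\partial D$ uniformly up to parametrization. Write $V$, $E$ and $F$ for the vertices, edges and faces strictly inside $\bd$. Choose any edge $e_0$ of $\bd$, and let $f_0\in F$ be the adjacent face.

Let $\Psi$ and $\Psi^\delta$ be conformal maps from $\D$ onto $D$ and onto the interior of $\bd$, with the same normalization at $0$. By Rad\'o's theorem \cite[Theorem 2.11]{Pom}, $\Psi^\delta\to\Psi$ uniformly on $\overline\D$. We use $\Psi^\delta$ to draw the graph in $\overline\D$, and call this \emph{disc coordinates}. Since $\Psi$ is a homeomorphism, two points are close in disc coordinates if and only if they are close in the plane, uniformly for small $\delta$. Balls $B(x,r)$ always refer to the original plane.

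\begin{lemma}\label{compact}
Let $O$ be relatively open in $\overline\D$ and let $O'\subset O$ be compact. Consider functions bounded by $1$, harmonic on $V\cap O$ and constant on $\bd\cap O$. The largest oscillation of such a function over a subset of $O'$ of diameter $\eps$ tends to $0$ as $\delta\to0$ and then $\eps\to0$. Every subsequential limit of such functions is continuous on $O$ and harmonic in $O\cap\D$.
\end{lemma}
\begin{proof}
Take two vertices at distance at most $\eps$ in the plane. If they are within $\sqrt\eps$ of $\bd$, apply Lemma~\ref{rsw}(b). Otherwise iterate Lemma~\ref{rsw}(c) between the scales $\eps$ and $\sqrt\eps$. This gives the first claim.

Let $h^\delta\to h$, and work in the plane in a closed ball $\overline B(z,r)$ inside $\Psi(O\cap\D)$. Run the walk of assumption (i). Let $\theta$ be its hitting time of $B(z,\eps)$, and $\theta'$ the next exit time from $B(z,r)$. On the event that $\theta$ precedes the exit from a fixed large disc, $h^\delta(X_{\theta'})-h^\delta(X_\theta)$ has mean zero. By (i), the same holds for $h$ and Brownian motion. Conditioning on this event and letting $\eps\to0$ gives the mean value property of $h$ on $\partial B(z,r)$.
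\end{proof}

\subsection{Double dimers and topological correlators}\label{dimers}
Mark the midpoint of every edge of $E\cup\bd$ and a point in every face of $F$. Join each midpoint to the ends of its edge and to the adjacent faces by polygonal arcs, called \emph{half-edges}. This tiles the domain by quadrilaterals, one for each corner of a face.

The \emph{Temperleyan approximation} of $D$ is the subgraph with black vertices $V\cup(F\setminus\{f_0\})$ and white vertices $E$. The half-edge from $x\in V$ to the midpoint of $xy$ has weight $q(x,y)$, and the other half-edges have weight $1$. A dimer cover is sampled with probability proportional to the product of its weights. The ensemble $\mathcal L^\delta$ consists of the loops formed by two independent covers.

Let $\omega$ be a $1$-form on $E$, that is, an antisymmetric function on oriented edges, extended by $0$ on $\bd$. Set
\[
K\omega(x)=\sum_yq(x,y)\omega(x,y)\quad(x\in V),\qquad K\omega(f)=\sum_{e\in\partial f}\omega(e)\quad(f\in F\setminus\{f_0\}),
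\]
where $\partial f$ is oriented counterclockwise. The alternating product of the signs of $K$ around each quadrilateral of the Temperleyan graph is negative, so $K$ is a Kasteleyn matrix. It is invertible, because dimer covers correspond to spanning forests rooted on $\bd$ \cite{KPW} and the walk reaches $\bd$ almost surely. We write $d\varphi(x,y)=\varphi(y)-\varphi(x)$.

On the discrete level, the punctures are arbitrary points $\lambda_j^\delta\to\lambda_j$ in the interior of quadrilaterals. Let $v_j\in V$ be the vertex of $\Gamma^\delta$ at a corner of the quadrilateral containing $\lambda_j^\delta$. In disc coordinates, $\lambda_j^\delta$ tends to $z_j=\Psi^{-1}(\lambda_j)$. Passing to a subsequence, we assume that $e_0$ tends to a point $\zeta\in\partial\D$. We choose $\Psi$ so that $z_1,\dots,z_n,\zeta$ are nonzero and have distinct arguments. Laminations for different small $\delta$ are identified through disc coordinates.

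The \emph{cut} $\cut_j$ is the radial segment from the $j$-th puncture to the unit circle, prolonged slightly outside. After moving the puncture within its quadrilateral, $\cut_j$ avoids all vertices and marked points. Let $\sigma_j(\cdot,\cdot)$ be the algebraic intersection number of an oriented edge or half-edge with $\cut_j$, counted positively in the direction of increasing argument.

Let $\mathcal X$ be the set of tuples $\rho=(M_1,\dots,M_n)$ of matrices in $\SL_2(\C)$ with trace $2$. Thus $N_j=M_j-I$ satisfies $N_j^2=0$. For a loop $\ell$, let $\rho(\ell)$ be the ordered product of the matrices $M_j^{\pm1}$ associated with its crossings of the cuts. Put $f_\Lambda(\rho)=\prod_{\ell\in\Lambda}\frac12\Tr\rho(\ell)$ for a lamination $\Lambda$. If $\Lambda^\delta$ is the lamination of $\mathcal L^\delta$, the \emph{topological correlator} is
\begin{equation}\label{tau}
\tau^\delta(\rho)=\E\prod_{\ell\in\mathcal L^\delta}\tfrac12\Tr\rho(\ell)=\sum_\Lambda\P(\Lambda^\delta=\Lambda)f_\Lambda(\rho).
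\end{equation}

Let $S_j$ be obtained from $K$ by multiplying the entry of each half-edge, oriented from black to white, by its intersection number $\sigma_j$. Multiplying these entries by $M_j^{\sigma_j}=I+\sigma_jN_j$ instead gives the twisted Kasteleyn matrix $K\otimes I+\sum_jS_j\otimes N_j$.

\begin{proposition}[Kenyon \cite{Ken}; see also \cite{Dub}]\label{kenyon}
For $\rho\in\mathcal X$,
\[
\tau^\delta(\rho)=\frac{\det(K\otimes I+\sum_jS_j\otimes N_j)}{(\det K)^2}.
\]
\end{proposition}

Basok and Chelkak prove that every entire function on $\mathcal X$ has a unique rapidly convergent expansion in the functions $f_\Lambda$, with coefficients bounded by sup norms on compact sets. We need only the following case.

\begin{theorem}[\cite{BC}]\label{coefficients}
For every lamination $\Lambda$ there are a compact set $\mathcal K\subset\mathcal X$ and a constant $C$ such that every finite sum $f=\sum_{\Lambda'}p_{\Lambda'}f_{\Lambda'}$ satisfies $|p_\Lambda|\le C\sup_{\mathcal K}|f|$.
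\end{theorem}

\subsection{Wilson's algorithm}\label{wilson}
Let $W\subset V$. The \emph{wired spanning forest} of $W$ assigns an outgoing edge to each vertex of $W$, without creating a cycle, with probability proportional to the product of the $q$'s. The \emph{branch} $\gamma_x$ from $x$ ends at a vertex $b_x\notin W$. Wilson's algorithm \cite{Wil} samples the forest by starting walks from the vertices in any order, stopping each when it leaves $W$ or meets an earlier branch, and erasing its loops.

Let $\tilde q$ be weights close to $q$. Write $Z(W)=\det(I-\tilde q)|_{W\times W}$, and let $H(x,b)$ be the total $\tilde q$-weight of the paths from $x\in W$ which first leave $W$ at $b$.

\begin{proposition}[Fomin \cite{Fom}; see also {\cite[Chapter 9]{LL}}]\label{fomin}
For distinct $x_1,\dots,x_k\in W$ and distinct $b_1,\dots,b_k\notin W$,
\begin{equation}\label{fominid}
Z(W)\det\big(H(x_i,b_j)\big)_{i,j}=\sum_{\pi\in\mathfrak S_k}\sgn(\pi)\sum_{\gamma_1,\dots,\gamma_k}\Big(\prod_i\tilde q(\gamma_i)\Big)Z\Big(W\setminus\bigcup_i\gamma_i\Big).
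\end{equation}
The inner sum is over disjoint self-avoiding paths $\gamma_i$ from $x_i$ which first leave $W$ at $b_{\pi(i)}$.
\end{proposition}

When $\tilde q=q$, a term of the inner sum divided by $Z(W)$ is the probability that $\gamma_1,\dots,\gamma_k$ are the branches from $x_1,\dots,x_k$. Hence
\begin{equation}\label{minors}
\det\big(H(x_i,b_j)\big)_{i,j}=\E\det\big(\one\{b_{x_i}=b_j\}\big)_{i,j}.
\end{equation}

\section{The jump problem}\label{jump}
In disc coordinates, surround the cuts by the sectors
\[
U_j^t=\{z\in\overline\D:\ |z|>|z_j|-ta,\ |\arg z-\arg z_j|<ta\},\qquad 1\le t\le6.
\]
Here $a>0$ is fixed so that the closures of the $U_j^6$ are disjoint and contain neither $0$ nor $\zeta$.

\subsection{Discrete version of the jump problem}
\begin{definition}
Let $\varphi$ be a function on the vertices of $U_j^2$ which vanishes on $\bd$, and put $g=\varphi-\varphi(v_j)$. Then $J_j\varphi$ is the unique function $\psi$ on $V\cup\bd$ such that
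\begin{equation}\label{jumpeq}
\sum_yq(x,y)\big(\psi(y)-\psi(x)+\sigma_j(x,y)g(y)\big)=0\qquad(x\in V),
\end{equation}
with $\psi=0$ on the counterclockwise arc of $\bd$ from $e_0$ to $\cut_j$, and $\psi=\varphi(v_j)$ on the rest of $\bd$. For $i\ne j$, let $J_{ij}\varphi$ be the restriction to $V\cap U_i^4$ of $\psi$ minus its constant value on $\bd\cap U_i^5$.
\end{definition}

Let $\mathsf X_j$ and $\mathsf Y_j$ be the spaces of functions on $V\cap U_j^4$ and on $V\cap U_j^2$, extended by $0$ on $\bd$. All spaces and their direct sums carry the sup norm. Define $H_j:\mathsf X_j\to\mathsf Y_j$ by $H_jf(x)=\E_xf(X_\theta)$, where $\theta$ is the exit time from $V\cap U_j^3$. For $f\in\mathsf Y_j$, let $f^\sharp$ be the function which is harmonic on $V\cap U_j^1$ and equals $f$ elsewhere. Note that $(H_jf)^\sharp=H_jf$.

Write $N_j=u_jw_j^{\top}$ with $|u_j|=|w_j|=\|N_j\|^{1/2}$, and set $m_{ij}=w_i^{\top}u_j$. Since $N_j$ is nilpotent, $m_{jj}=0$. Finally, let $H=\bigoplus_jH_j$, and let $R:\bigoplus_j\mathsf Y_j\to\bigoplus_i\mathsf X_i$ have blocks
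\[
R_{ij}f=m_{ij}J_{ij}f^\sharp\quad(i\ne j),\qquad R_{jj}=0.
\]

\begin{proposition}\label{formula}
For every $\rho\in\mathcal X$ we have $\tau^\delta(\rho)=\det(I-RH)$.
\end{proposition}
\begin{proof}
Put $A_j=K^{-1}S_j$.

\emph{Step 1: one cut.} Let $\varphi,g,\psi$ be as in the definition, with $\varphi$ extended by zero, and drop the index of $\sigma_j$. For an edge $xy$ of $E\cup\bd$ with midpoint $e$, set
\[
\eta(x,y)=\sigma(x,e)g(x)-\sigma(y,e)g(y).
\]
This form vanishes on the edges that do not meet $\cut_j$. We claim that
\begin{equation}\label{onecut}
A_j\,d\varphi=-(d\psi+\eta)\quad\text{on }E.
\end{equation}
Since $\sigma(x,y)=\sigma(x,e)-\sigma(y,e)$, equation \eqref{jumpeq} gives, for $x\in V$,
\[
K(d\psi+\eta)(x)=\sum_yq(x,y)\sigma(x,e)\big(g(x)-g(y)\big)=-S_jd\varphi(x).
\]
Next let $f\ne f_0$ be a face with boundary vertices $x_k$, and let $\hat e_k$ be the midpoint of $x_kx_{k+1}$. The boundary of the quadrilateral $(x_k,\hat e_k,f,\hat e_{k-1})$ has intersection number zero with $\cut_j$, unless the quadrilateral contains the puncture. In that case $x_k=v_j$ and $g(x_k)=0$. The circulation of $\eta$ around $f$ is therefore
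\[
\sum_kg(x_k)\big(\sigma(x_k,\hat e_k)-\sigma(x_k,\hat e_{k-1})\big)=\sum_kg(x_k)\big(\sigma(f,\hat e_k)-\sigma(f,\hat e_{k-1})\big)=-S_jd\varphi(f).
\]
The boundary values of $\psi$ make $d\psi+\eta$ vanish on every edge of $\bd$ other than $e_0$. So this circulation equals $K(d\psi+\eta)(f)$, and \eqref{onecut} follows.

\emph{Step 2: reduction.} Let $P_j$ be the restriction of $1$-forms to the edges with both ends in $U_j^1$. The form $A_j\omega$ depends only on $P_j\omega$. Proposition~\ref{kenyon} and the identity $\det(I+AB)=\det(I+BA)$ give
\[
\tau^\delta(\rho)=\det\Big(I+\sum_jA_j\otimes N_j\Big)=\det\big(I+(m_{ij}P_iA_j)_{i,j}\big).
\]
For each $y\in V\cap U_i^4$, fix a path from $\bd$ to $y$ inside $U_i^5$. One exists, since we may follow the boundaries of the faces met by a radial segment. Let $I_i\omega(y)$ be the sum of $\omega$ along this path.

Let $j\ne i$, and let $\omega'=A_j\omega$ for an arbitrary $\omega$. Then $K\omega'=S_j\omega$ vanishes in $U_i^6$. A closed path in $U_i^5$ has winding number zero around every face not contained in $U_i^6$, so the sum of $\omega'$ along it is zero. It follows that $\omega'=d(I_i\omega')$ on the edges with both ends in $U_i^4$, and that $I_i\omega'$ is harmonic on $V\cap U_i^3$. Hence $P_iA_j=D_iI_iA_j$, where $D_if=P_i\,d(H_if)$. Exchanging the factors once more,
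\[
\tau^\delta(\rho)=\det\big(I+(m_{ij}I_iA_jD_j)_{i,j}\big).
\]
By \eqref{onecut}, $I_iA_jD_jf=-J_{ij}H_jf$ for $i\neq j$, which completes the proof.
\end{proof}

\subsection{A uniform bound}
In this subsection we fix $j$ and write $\lambda=\lambda_j^\delta$, $v=v_j$, $\sigma=\sigma_j$ and $d(x)=|x-\lambda|$.

\begin{proposition}\label{bound}
If $\varphi\in\mathsf Y_j$ is harmonic on $V\cap U_j^1$, then $\|J_j\varphi\|\le C\|\varphi\|$.
\end{proposition}

We may assume that $\varphi$ is real and $\|\varphi\|\le1$. For a stopping time $\theta$, put
\[
\Sigma_\theta=\sum_{t<\theta}\sigma(X_t,X_{t+1})g(X_{t+1}),\qquad k_\theta=\sum_{t<\theta}\sigma(X_t,X_{t+1}).
\]
If $\theta_\partial$ is the hitting time of $\bd$, then \eqref{jumpeq} gives $|J_j\varphi(x)-\E_x\Sigma_{\theta_\partial}|\le1$. If $\theta$ is the exit time from a subset of $V\cap U_j^1$, then
\begin{equation}\label{parts}
\E_x\Sigma_\theta=\E_x\big[k_\theta\,g(X_\theta)\big],
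\end{equation}
because $k_\theta g(X_\theta)-\Sigma_\theta=\sum_{t<\theta}k_t\,(g(X_{t+1})-g(X_t))$ has mean zero.

At the lattice scale nothing prevents the walk from circling the puncture a huge number of times. The next lemma replaces its winding by that of two self-avoiding branches. Differentiating with respect to a twist along a cut is a device of Kenyon and Wilson \cite{KW}.

\begin{lemma}\label{core}
Let $W\subset V\cap U_j^1$ contain $v$, and suppose that every vertex of $V\setminus W$ is joined to $\bd$ by a path avoiding $W$. Let $\theta$ be the exit time from $W$. In the wired spanning forest of $W$, let $\kappa_x$ be the sum of $\sigma$ along $\gamma_x$. Then, for $x\in W$,
\[
\E_x\Sigma_\theta=\E\big[\kappa_x\big(\varphi(b_x)-\varphi(b_v)\big)+\kappa_v\big(\varphi(b_x)-\varphi(x)\big)\big].
\]
\end{lemma}
\begin{proof}
Use Proposition~\ref{fomin} with $\tilde q=qe^{s\sigma}$, and denote the resulting quantities by $Z_s$ and $H_s$. A cycle in $W$ that avoids a path from $v$ to the complement of $W$ does not surround $\lambda$, so $\sigma$ sums to zero along it. Hence, whenever one of the paths in \eqref{fominid} starts at $v$, the determinant on the right does not depend on $s$. With $z_s=Z_s(W)/Z_0(W)$, we obtain
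\begin{align*}
z_sH_s(v,b)&=\E\big[e^{s\kappa_v};\,b_v=b\big],\\
z_s\big(H_s(x,b)H_s(v,b')-H_s(x,b')H_s(v,b)\big)&=\E\big[e^{s(\kappa_x+\kappa_v)}\big(\one_{b_x=b,\,b_v=b'}-\one_{b_x=b',\,b_v=b}\big)\big].
\end{align*}
Differentiate both identities at $s=0$, and use the first to eliminate $\dot H_0(v,\cdot)$ from the second. The terms containing $\dot z_0$ cancel. With $\mu(b)=\E[\kappa_v;b_v=b]$, this leaves
\begin{multline*}
\dot H_0(x,b)H_0(v,b')-\dot H_0(x,b')H_0(v,b)\\
=\E\big[(\kappa_x+\kappa_v)\big(\one_{b_x=b,\,b_v=b'}-\one_{b_x=b',\,b_v=b}\big)\big]-H_0(x,b)\mu(b')+H_0(x,b')\mu(b).
\end{multline*}
Multiply by $\varphi(b)$ and sum over $b$ and $b'$. The left side becomes $\sum_b\dot H_0(x,b)g(b)$, which is $\E_x\Sigma_\theta$ by \eqref{parts}. The right side becomes
\[
\E\big[(\kappa_x+\kappa_v)(\varphi(b_x)-\varphi(b_v))\big]-\varphi(x)\E\kappa_v+\E[\kappa_v\varphi(b_v)],
\]
which is the claimed expression.
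\end{proof}

Fix $s_0>0$ so small that $B(\lambda,2s_0)$ lies in $U_j^1$ and stays away from $\bd$. Let $r_*=L_1\delta$, where $L_1\ge L$ is a large constant. For $r_*\le r\le s_0/64$, set
\begin{gather*}
\mathcal A_r=\{x:4r\le d(x)\le8r\},\qquad p_r=\min_{\mathcal A_r}h_r,\\
h_r(x)=\P_x\big(X\text{ leaves }B(\lambda,s_0)\text{ before hitting }\{d\le2r\}\big).
\end{gather*}
The walk may visit scale $r$ about $1/p_r$ times, and our assumptions allow $p_r$ to be polynomially small. The following estimate compensates for this.

\begin{lemma}\label{flat}
For $r_*\le r\le s_0/64$ we have $\osc_{\{d\le8r\}}\varphi\le Cr^\beta p_r$.
\end{lemma}
\begin{proof}
Write $h=h_r$, and let $\theta$ be the exit time from $\{2r<d<s_0\}$. Put
\[
\varphi_1(x)=\E_x[\varphi(X_\theta);\,d(X_\theta)\ge s_0],
\]
so that $-h\le\varphi_1\le h$. Both $h$ and $\varphi_1$ vanish on $\{d\le2r\}$.

Suppose that $m h\le\varphi_1\le m'h$ on $\{d\le r'\}$, where $32r\le r'\le s_0$. At a given vertex of $\{r'/8\le d\le r'/4\}$, one of the nonnegative functions $\varphi_1-mh$ and $m'h-\varphi_1$ is at least $(m'-m)h/2$. By Lemma~\ref{rsw}(c), this function is at least $c(m'-m)h$ on the whole annulus. By the maximum principle, the same holds on $\{d\le r'/4\}$. So $m'-m$ shrinks by a fixed factor when $r'$ is divided by $4$. Iterating, we find a constant $m_0$ such that
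\[
|\varphi_1-m_0h|\le\eps h\quad\text{on }\{d\le8r\},\qquad\eps=Cr^\beta.
\]
The function $\tilde\varphi=\varphi-m_0$ then satisfies, for $x\in\mathcal A_r$,
\begin{equation}\label{inner}
\big|\tilde\varphi(x)-\E_x[\tilde\varphi(X_\theta);\,d(X_\theta)\le2r]\big|\le\eps h(x).
\end{equation}
The extrema of $\tilde\varphi$ on $\{d\le8r\}$ are attained in $\mathcal A_r$. Applying \eqref{inner} where $|\tilde\varphi|$ is largest gives $\max|\tilde\varphi|\le\eps h(x)+(1-h(x))\max|\tilde\varphi|$. Hence $|\tilde\varphi|\le\eps$ on $\{d\le 8r\}$. Using \eqref{inner} again,
\[
\osc_{\{d\le8r\}}\varphi\le\osc_{\{d\le2r\}}\varphi+4\eps\max_{\mathcal A_r}h.
\]
Finally, Lemma~\ref{rsw}(c) gives $\osc_{\{d\le2r\}}\varphi\le(1-c)\osc_{\{d\le8r\}}\varphi$ and $\max_{\mathcal A_r}h\le Cp_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bound}]
Choose a small constant $\eps_0$, and then $L_1$ large. Let $W_*$ consist of the vertices of $B(\lambda,2r_*)$ and those that they separate from $\bd$. By Lemma~\ref{rsw}(a), $W_*\subset B(\lambda,3r_*)$, so $|W_*|\le C$ by bounded density.

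Cut the walk, stopped at $\theta_\partial$, into successive \emph{pieces}. A piece starting at $x$ ends on leaving $W_*$ if $d(x)\le r_*$. Otherwise it ends on leaving $V\cap B(x,\eps_0\min\{d(x),1\})$. Let $\Sigma(x)$ be the mean contribution to $\Sigma_{\theta_\partial}$ of a piece starting at $x$.

Suppose $d(x)>r_*$. If $\eps_0$ is small enough, then in disc coordinates the piece lies in a convex set that avoids the puncture, and it lies in $U_j^1$ whenever its ball is within one edge of $\cut_j$. This follows from the uniform convergence of $\Psi^\delta$ and its bounded distortion near the puncture. Thus either $\Sigma(x)=0$, or \eqref{parts} applies with $|k_\theta|\le1$.

Suppose $d(x)\le r_*$. Each edge meeting $W_*$ is nearly straight in disc coordinates, so $|\sigma|\le2$ on it. Lemma~\ref{core} then gives $|\Sigma(x)|\le C\osc_{\{d\le4r_*\}}\varphi$.

Now sort the pieces by scale. Say that a piece has scale $r_*$ if $d(x)\le r_*$, and scale $r=2^mr_*$ with $m\geq1$ if $r/2<d(x)\le r\le s_0/64$. Call the remaining pieces large. The two cases above and Lemma~\ref{flat} give
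\[
|\Sigma(x)|\le Cr^\beta p_r\ \text{ at scale }r,\qquad|\Sigma(x)|\le2\ \text{ for large pieces}.
\]

From the start of a piece of scale $r$, chain rectangles along a ray pointing away from $\lambda$, taking them smaller than the displacement of any piece along the way. With probability at least $c$, the walk reaches $\mathcal A_r$ within $C$ pieces. It then leaves $B(\lambda,s_0)$ before hitting $\{d\le2r\}$ with probability at least $p_r$. From there it reaches $\bd$ before $\{d\le2r\}$ with probability at least $c$. By the strong Markov property, the mean number of pieces of scale $r$ is at most $C/p_r$. In the same way, the mean number of large pieces is at most $C$. Summing over dyadic $r$,
\[
|\E_x\Sigma_{\theta_\partial}|\le C+C\sum_rr^\beta\le C.\qedhere
\]
\end{proof}

\subsection{Continuum version of the jump problem}
We work in disc coordinates, where $\cut_j$ converges to the radial segment $\cut_j^0$ from $z_j$ to $\partial\D$. Near a point of $\cut_j^0$ other than its ends, let $\chi$ be the indicator of the side with larger argument.

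Let $\varphi$ be continuous on $U_j^1$, harmonic in its interior and zero on $\partial\D$. A solution of the \emph{continuum jump problem} is a bounded harmonic function $\psi$ on $\D\setminus\cut_j^0$ with two properties:
\begin{itemize}
\item $\psi+\chi\,(\varphi-\varphi(z_j))$ extends harmonically across the interior of $\cut_j^0$;
\item $\psi$ has boundary values $0$ on the open counterclockwise arc from $\zeta$ to $\cut_j^0$, and $\varphi(z_j)$ on the complementary open arc.
\end{itemize}
There is at most one solution. Indeed, the difference of two solutions is bounded and harmonic in $\D\setminus\{z_j\}$, and it vanishes on $\partial\D$ outside two points.

\begin{proposition}\label{converge}
Let $f$ be continuous on the closure of $U_j^4$. Then $J_jH_jf$ converges, uniformly on compact subsets of $\overline\D\setminus(\cut_j^0\cup\{\zeta\})$, to a function that depends only on $f$, $z_j$, $\zeta$ and $a$.
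\end{proposition}
\begin{proof}
By Lemmas~\ref{compact} and~\ref{rsw}(b), any subsequential limit of $x\mapsto\E_xf(X_\theta)$ is bounded and harmonic in the interior of $U_j^3$. Apart from the two corners, it has boundary values $f$ inside $\D$ and $0$ on $\partial\D$. This determines the limit $\varphi$. So $\varphi^\delta=H_jf$ converges to $\varphi$ uniformly on $U_j^2$.

By Proposition~\ref{bound}, the functions $\psi^\delta=J_j\varphi^\delta$ are uniformly bounded. They are harmonic away from the cut. Near an interior point of the cut, we have $\sigma_j(x,y)=\chi^\delta(y)-\chi^\delta(x)$, where $\chi^\delta$ is the indicator of the side of $\cut_j$ with larger argument. Since $\varphi^\delta$ is harmonic, \eqref{jumpeq} says that $\psi^\delta+\chi^\delta(\varphi^\delta-\varphi^\delta(v_j))$ is harmonic there. By Lemma~\ref{compact}, the $\psi^\delta$ have subsequential limits, and each of them solves the continuum jump problem for $\varphi$. Uniqueness completes the proof.
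\end{proof}

\section{Scaling limit of the double-dimer loops}\label{limit}
Proposition~\ref{converge} gives convergence of $RH$ on fixed test functions. This does not by itself control a determinant whose size tends to infinity. The missing compactness comes from Wilson's algorithm.

\subsection{Schramm's finiteness theorem}
For each $j$, sample independently the wired spanning forest of $V\cap U_j^3$. Let $\mathcal N_j$ be the number of distinct vertices of $V$ at which the branches from $V\cap U_j^2$ end. The following variant of Schramm's theorem \cite{Sch} is proved in Appendix~\ref{appB}.

\begin{theorem}\label{schramm}
There is a constant $C$ such that $\E\,t^{\mathcal N_j}\le e^{Ct}$ for all $t\ge1$ and all small $\delta$.
\end{theorem}

\begin{corollary}\label{detbound}
Every linear map $B:\bigoplus_j\mathsf Y_j\to\bigoplus_j\mathsf X_j$ satisfies $|\det(I-BH)|\le e^{C(1+\|B\|)}$. Moreover, for each $b>0$ there is a constant $C_b$, independent of $\delta$, such that
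\[
|\det(I-BH)-\det(I-B'H)|\le C_b\|B-B'\|\qquad\text{whenever }\|B\|,\|B'\|\le b.
\]
\end{corollary}
\begin{proof}
Define the random matrix $\hat H=\bigoplus_j\hat H_j$ by $\hat H_jf(x)=f(b_x)$. It has norm at most $1$ and rank at most $\mathcal N=\sum_j\mathcal N_j$. By \eqref{minors} and independence, each minor of $H$ is the mean of the corresponding minor of $\hat H$. By the Cauchy--Binet formula, $\det(I-BH)$ is a linear combination of minors of $H$ with coefficients depending only on $B$. Therefore
\[
\det(I-BH)=\E\det(I-B\hat H).
\]
The matrix $B\hat H$ has at most $\mathcal N$ nonzero eigenvalues, each of modulus at most $\|B\|$. Hence $|\det(I-BH)|\le\E(1+\|B\|)^{\mathcal N}$, and Theorem~\ref{schramm} gives the first bound. The second follows from Cauchy's estimate on the complex line through $B$ and $B'$.
\end{proof}

\subsection{Convergence of the correlators}
\begin{proposition}\label{correlators}
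The functions $\tau^\delta$ converge, uniformly on compact subsets of $\mathcal X$, to a limit that depends only on $z_1,\dots,z_n$ and $\zeta$.
\end{proposition}
\begin{proof}
Let $\rho$ range over a compact set, so that the $m_{ij}$ are bounded. By Proposition~\ref{bound}, $\|R\|\le C$.

Fix $\eps>0$. On the closure of each $U_i^4$, choose a finite continuous partition of unity by functions whose supports have diameter at most $\eps$. Denote all these functions by $\chi_1,\dots,\chi_k$. For each $l$, choose a point of $U_i^4\cap\D$ where $\chi_l>0$, and vertices $y_l\in V$ converging to it. Define $\Pi f=\sum_lf(y_l)\chi_l$, so that $\|\Pi\|\le1$.

For $i\ne j$, the function $J_{ij}f^\sharp$ is the restriction of a function which is harmonic on $V\cap U_i^5$, zero on $\bd\cap U_i^5$, and bounded by $C\|f\|$. Lemma~\ref{compact} thus gives
\[
\lim_{\eps\to0}\limsup_{\delta\to0}\|R-\Pi R\|=0.
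\]
By Proposition~\ref{formula} and Corollary~\ref{detbound}, it follows that
\[
\lim_{\eps\to0}\limsup_{\delta\to0}\sup_\rho\big|\tau^\delta(\rho)-\det(I-\Pi RH)\big|=0.
\]
On the other hand,
\[
\det(I-\Pi RH)=\det\big(\one_{l=l'}-RH\chi_{l'}(y_l)\big)_{1\le l,l'\le k}.
\]
This determinant has fixed size. Each $RH\chi_{l'}(y_l)$ is either zero or of the form $m_{ij}J_{ij}H_j\chi_{l'}(y_l)$. By Proposition~\ref{converge}, it converges uniformly in $\rho$ to a limit that does not depend on the graphs, on $D$ or on $\bd$, given $z_1,\dots,z_n,\zeta$. Letting $\eps\to0$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
It suffices to work along subsequences for which $e_0$ converges, as we have done. Let $\Psi_\square$ be a conformal map from $\D$ onto the unit square that sends $\zeta$ to a corner. Consider the square lattice approximations of Appendix~\ref{appA}, with $f_0$ at this corner and punctures $\Psi_\square(z_j)$. They satisfy the assumptions of Section~\ref{graph}. By Proposition~\ref{correlators}, their correlators and the $\tau^\delta$ have the same limit, uniformly on compact subsets of $\mathcal X$.

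By \eqref{tau}, the difference of two correlators is a finite linear combination of the $f_\Lambda$. Theorem~\ref{coefficients} shows that, for each $\Lambda$, the difference between $\P(\Lambda^\delta=\Lambda)$ and its square lattice counterpart tends to zero. By Theorem~\ref{square} and the conformal invariance of $\CLE_4$, $\P(\Lambda^\delta=\Lambda)$ converges to the probability that $\mathcal L$ has lamination $\Lambda$. These limits sum to $1$, so the convergence holds in total variation.\qed

\subsection{Proof of Corollary~\ref{cor}}
We may argue along a sequence of mesh sizes. Normalize the area of $D$ to be $1$, and identify each loop with its interior. Almost surely, $\mathcal L$ has finitely many loops of area at least $\eps/4$. We can therefore partition $D$ into cells $Q_1,\dots,Q_k$ so that, with probability at least $1-\eps/3$, each of these loops differs from a union of cells by area at most $\eps/4$.

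Take $m\ge2/\eps$ independent uniform points of $D$ as punctures. In either ensemble, any two loops are nested or disjoint. So, for each $i$, the sets $\ell\cap Q_i$ form a class of Vapnik--Chervonenkis dimension at most $2$. By \cite{VC}, we can choose $m$, independently of $\delta$, so that the following holds with probability at least $1-\eps/6$ for each ensemble. For all loops $\ell$ and all $i$, the proportion of punctures in $\ell\cap Q_i$ is within $\eps/(16k)$ of its area.

By Theorem~\ref{main} and bounded convergence, for small $\delta$ we can couple the ensembles given the punctures so that their laminations agree with probability at least $1-\eps/3$. Suppose that all these events occur, and match loops according to their homotopy classes. An unmatched loop contains at most one puncture, so its area is at most $1/m+\eps/16\le\eps$.

Two matched loops $\ell^\delta$ and $\ell$ contain the same punctures, so their areas in each cell differ by at most $\eps/(8k)$. If $\ell$ has area less than $\eps/4$, then $\ell^\delta$ has area less than $3\eps/8$. Otherwise $\ell$ is within $\eps/4$ of a union of cells, and $\ell^\delta$ is within $3\eps/8$ of the same union. In both cases their symmetric difference has area less than $\eps$.\qed

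\appendix
\section{The square lattice}\label{appA}
Let $D$ be the unit square and $\delta=1/m$. Take $\Gamma^\delta=\delta\Z^2$ with $q=1/4$, let $\bd=\partial D$, and let $f_0$ be a corner face. The Temperleyan approximation is then a $(2m-1)\times(2m-1)$ grid with one corner removed and the uniform measure on its dimer covers.

\begin{theorem}[\cite{Dub,BC,BW}]\label{square}
For these approximations, any distinct punctures and any lamination $\Lambda$, the probability $\P(\Lambda^\delta=\Lambda)$ converges to the probability that nested $\CLE_4$ in $D$ has lamination $\Lambda$.
\end{theorem}

The convergence is proved in \cite{BC} for Temperleyan square lattice approximations of simply connected domains, building on \cite{Dub}. The identification of the limit in \cite{BC} is conditional on a crossing estimate for $\CLE_4$, which is proved in \cite{BW}.

\section{Proof of Theorem~\ref{schramm}}\label{appB}
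We run Wilson's algorithm from successively finer nets, as in \cite{Sch,BLR,Pang}. Distances are measured in the plane. Put $V_0=V\cap U_j^2$. Choose $a'>0$, independent of $\delta$, such that both $\dist(V_0,V\setminus U_j^3)$ and the diameter of $\bd$ are at least $4a'$. For $m\ge1$, let
\[
O_m=\{x\in V:\dist(x,V_0)\le a'(1+1/m)\}.
\]
Let $m_*$ be the largest integer with $2^{-m_*}\ge L\delta$. For $m<m_*$, form $Q_m$ by choosing one vertex of $O_m$ in each square of the grid $2^{-m}\Z^2$ that meets $O_m$. Put $Q_{m_*}=V_0$. Then $|Q_m|\le C4^m$ for all $m\le m_*$, by bounded density when $m=m_*$.

Run the algorithm from $Q_1,Q_2,\dots,Q_{m_*}$ in this order. Call a walk \emph{successful} if it reaches $V\setminus U_j^3$ before hitting $\bd$ or an earlier branch. Then $\mathcal N_j$ is at most the number of successful walks.

Consider a walk started in $Q_m$, where $m\geq2$ and $2^{4-m}<a'$. To be successful, it must reach distance $a'/m^2$ from its starting point, and until then it stays in $O_{m-1}$. Every vertex $y\in O_{m-1}$ is within $2^{2-m}$ of a vertex of $Q_{m-1}$. The branch from that vertex has already been sampled, and it either has diameter at least $2a'$ or ends on $\bd$. By Lemma~\ref{rsw}(b), a walk at $y$ is stopped before leaving $B(y,2^{3-m})$ with probability at least $c$. By the strong Markov property, the conditional probability of success, given the earlier walks, is at most
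\[
\eps_m=C\exp(-c2^m/m^2).
\]
After increasing $C$, this bound also holds for the finitely many remaining values of $m$. Conditioning on the walks one at a time,
\[
\E\,t^{\mathcal N_j}\le\prod_m(1+t\eps_m)^{|Q_m|}\le\exp\Big(Ct\sum_{m\ge1}4^m\eps_m\Big)\le e^{C't}.\qed
\]

\end{document}
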